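# Constant Milnor number implies a simultaneous log canonical model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every μ-constant family of isolated hypersurface singularities, in any dimension $n\ge2$, has constant $L^2$-plurigenera and volume and admits a simultaneous log canonical modification. For an arbitrary deformation, we bound the jump of the embedded plurigenera by a polar multiplicity of the Jacobian ideal. The same method extends the de Jong–Oort theorem on families of curves to varieties of general type of any dimension.

## 1. Introduction

### The problem

A long-standing question asks whether a family of isolated hypersurface singularities with constant Milnor number can be resolved simultaneously (see [Te, LMS]). Resolutions are not unique, but each singularity has a unique log canonical (lc) modification. We settle the question for this modification.

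Let $M$ be a normal Gorenstein analytic germ and $\Delta$ an effective $\mathbb Q$-Cartier divisor. We identify prime divisors over $M$ with their valuations $v$, and write $A_{M,\Delta}(v)$ for the log discrepancy. Put
$$\mathfrak a_m(M,\Delta)=\{h\in\mathcal O_M:\ v(h)+mA_{M,\Delta}(v)\ge0\ \text{ for all }v\}.$$
It suffices to test the divisors on one log resolution. Write $\mathfrak a_m(M)$ if $\Delta=0$, and define $\mathfrak d_m(M)$ in the same way with strict inequalities. If the pair is algebraic and $\Delta$ is reduced, then $\bigoplus_m\mathfrak a_m(M,\Delta)$ is finitely generated and its Proj is the lc modification [OX].

Let $X=\{f=0\}\subset(\mathbb C^{n+1},0)$ be an isolated singularity with $n\ge2$. It is algebraic by finite determinacy. For rational $c\in[0,1]$, set
$$\ell_{m,c}(f)=\dim \mathcal O_{\mathbb C^{n+1}}/\mathfrak a_m(\mathbb C^{n+1},cX),$$
$$\lambda_m(X)=\dim\mathcal O_X/\mathfrak a_m(X),\qquad \delta_m(X)=\dim\mathcal O_X/\mathfrak d_m(X).$$
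The $\lambda_m$ are Morales' plurigenera and the $\delta_m$ are Watanabe's $L^2$-plurigenera. The volume is $\operatorname{vol}(X)=\lim n!\,\lambda_m/m^n$ [BdFF, Fu].

### Previous results

In a μ-constant family, the following are known to be constant:

- the topological type, by Lê–Ramanujam [LR] for $n\ne2$ and OpenAI [OA] for $n=2$;
- the multiplicity, by Fernández de Bobadilla–Pełka [FP];
- the spectrum, by Varchenko [Va], and hence the geometric genus $\delta_1$ [Sa].

For surfaces, the main step of [OA] is constancy of the volume. It is proved with the logarithmic Bogomolov–Miyaoka–Yau inequality for surfaces, and simultaneous models then come from Okuma's work [Ok].

For $n\ge3$, the results I know on simultaneous models need extra hypotheses. Leyton-Álvarez, Mourtada and Spivakovsky [LMS] construct simultaneous embedded resolutions of Newton non-degenerate μ-constant families. Ishii [I2] and Hennings [He] construct simultaneous canonical or lc models in special cases. For general normal singularities of dimension at least three, the volume is not determined by the topology of the link [Fu].

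### New results

Write $f_t(x)=F(x,t)$, $X_t=\{f_t=0\}$ and $\mathcal X=\{F=0\}$. Let $T$ be a disc.

**Theorem A.** *Let $F$ be holomorphic near $\{0\}\times T\subset\mathbb C^{n+1}\times T$, where $n\ge2$. Suppose that $f_t(0)=0$ and that $\mu(f_t,0)$ is finite and constant.*

1. *The numbers $\ell_{m,c}(f_t)$ and $\delta_m(X_t)$ for $m\ge1$, the numbers $\lambda_m(X_t)$ for $m\ge2$, and $\operatorname{vol}(X_t)$ are independent of $t$.*
2. *Let $(M,\Delta)$ be $(\mathcal X,0)$ or $(\mathbb C^{n+1}\times T,\mathcal X)$. Near each point of $\{0\}\times T$ there are a projective modification $W\to M$ and a divisor $\Delta_W$ with the following properties. The space $W$ is normal and flat over $T$, the divisor $K_W+\Delta_W$ is $\mathbb Q$-Cartier, and every fibre of $(W,\Delta_W)$ is the lc modification of $(M_t,\Delta_t)$.*

No base change or non-degeneracy assumption is needed. There is also a quantitative version for all deformations.

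**Theorem B.** *Let $F\in\mathbb C\{x_0,\dots,x_n,t\}$, $n\geq 2$, be any deformation of an isolated singularity $f_0$. For small $t\neq0$ put*
$$\rho=\mu(f_0)-\sum_{x\in\operatorname{Sing}X_t}\mu(f_t,x).$$
*Then for all small $t\ne0$, all $m\ge1$ and all rational $c\in[0,1]$,*
$$0\ \le\ \ell_{m,c}(f_0)-\sum_{x\in\operatorname{Sing}X_t}\ell_{m,c}(f_t,x)\ \le\ \binom{2nm+n}{n+1}\rho .$$

In particular, the embedded volume $\lim (n+1)!\,\ell_{m,1}/m^{n+1}$ jumps by at most $(2n)^{n+1}\rho$.

The third theorem is due to de Jong and Oort [dJO] when the fibres are curves.

**Theorem C.** *Let $S$ be a smooth complex variety, $D\subset S$ a simple normal crossing divisor, and $U=S\setminus D$. Let $V\to U$ be a smooth projective family of varieties of general type. Then the map from $U$ to the Kollár–Shepherd-Barron coarse moduli space $\overline M$, given by the canonical models, extends to a morphism $S\to\overline M$.*

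*If the family of canonical models extends to a stable family over the generic points of $D$, then it extends to a stable family over $S$.*

To my knowledge, Theorem A is new for $n\geq3$, Theorem B is new, and Theorem C is new for fibres of dimension at least two. I do not claim a smooth simultaneous resolution, or a simultaneous canonical (as opposed to log canonical) modification.

### Method

The setup of §4 resembles that of Cid-Ruiz [CR]. He compares two nested graded algebras over a local ring through the Kleiman–Thorup polar multiplicities of an auxiliary associated graded ring. He computes these multiplicities by saturating, cutting and taking lengths.

Our two algebras are the lc algebra of the special fibre and the flat limit of the lc algebras of the nearby fibres. The auxiliary ring is the associated graded ring of the relative Jacobian ideal, and the polar multiplicity is $\rho$.

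Connecting the Jacobian ideal with the lc algebras requires a new ingredient, the Hartogs theorem of §2. Its proof uses the cyclic cover construction of Viehweg–Zuo [VZ] (see also [PS]). It also uses norms of iterated Kodaira–Spencer classes, as in [VZ, TY].

## 2. A Hartogs theorem for pluricanonical integrals

Let $P\subset\mathbb C^k$ be a polydisc about $0$ of radius at most $1/2$, and let $D=\{z_1\cdots z_a=0\}$. Let $g:\mathcal V\to P$ be a projective surjection from a connected complex manifold of dimension $n+k$. Put $K=K_{\mathcal V/P}$, and let $\mathcal J$ be the ideal of maximal minors of $dg$.

**Proposition 2.1.** *Let $\sigma$ be a meromorphic section of $K^{\otimes m}$ which, over $P\setminus D$, is a holomorphic section of $\mathcal J^{2nm}K^{\otimes m}$. For a regular value $z\notin D$ of $g$, put*
$$\nu(z)=\int_{V_z}|\sigma|^{2/m}.$$
*Let $b_1,\dots,b_a\in\mathbb R$. Suppose that $\nu\prod|z_i|^{b_i}$ is bounded near every point of $D$ outside an analytic set of codimension at least two in $P$. Then $\nu\prod|z_i|^{b_i+\epsilon}$ is bounded near $0$ for every $\epsilon>0$.*

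We use two standard facts about a polarized variation of Hodge structure, with Hodge norm $\|\cdot\|$ and Higgs field $\theta$ [Gr, Sc].

**(H1)** If $u$ is a nonvanishing holomorphic section of a graded Hodge bundle, Griffiths' curvature formula gives
$$\partial_w\bar\partial_w\log\|u\|^2\ge-\|\theta_wu\|^2/\|u\|^2$$
for every tangent vector $w$.

**(H2)** On a product of discs and punctured discs, $\theta$ is bounded with respect to the Poincaré metric. This is the Schwarz lemma for period maps.

*Proof.* Assume $\sigma\neq0$. We shrink $P$ when necessary.

**Step 1: taking a root.** Resolve an irreducible component of the cover obtained by taking an $m$-th root of $\sigma$. This gives a manifold $\mathcal Z$ projective over $P$, a generically finite surjection $\pi:\mathcal Z\to\mathcal V$, and a meromorphic section $\tau$ of $\pi^*K$ with $\tau^m=\pi^*\sigma$. The section $\tau$ is holomorphic over $P\setminus D$. Choose integral Kähler forms with $\omega_{\mathcal Z}\ge\pi^*\omega_{\mathcal V}$.

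Choose a hypersurface $\Sigma\subset P$, with no component in $D$, such that $g$ and $g\pi$ are submersions over $P^\circ=P\setminus(D\cup\Sigma)$. The primitive cohomology $H^n_{\rm prim}(Z_z)$ is a polarized variation of Hodge structure on $P^\circ$.

There are natural maps
$$H^q(V_z,\Omega^p_{V_z}\otimes K^{-1})\longrightarrow H^q(Z_z,\Omega^p_{Z_z}),\qquad[\alpha]\longmapsto[\tau\,\pi^*\alpha].\tag{2.1}$$
Let $u_0$ be the image of $1\in H^0(V_z,\Omega^n_{V_z}\otimes K^{-1})$. It is a holomorphic section of the bundle $H^{n,0}$, and $\|u_0\|^2$ is a fixed positive multiple of $\nu$.

The operators $\theta_i=\theta_{\partial/\partial z_i}$ commute. For $I\in\mathbb N^k$ put $u_I=\theta^Iu_0$. This is a holomorphic section of $H^{n-|I|,|I|}_{\rm prim}$, and it vanishes if $|I|>n$.

**Step 2: each $\|u_I\|$ is bounded near every point of $P\setminus D$.** Work in a chart of $\mathcal V$. Let $M_\alpha$ be the maximal minors of $dg$, and put $|\mathcal J|^2=\sum|M_\alpha|^2$. Cramer's rule gives holomorphic vector fields $\zeta_{\alpha i}$ with $dg(\zeta_{\alpha i})=M_\alpha\,\partial/\partial z_i$. Thus
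$$|\mathcal J|^{-2}\sum_\alpha\overline{M_\alpha}\,\zeta_{\alpha i}$$
lifts $\partial/\partial z_i$ away from the critical locus. Patch these lifts with a partition of unity. We obtain smooth lifts $\xi_i$ satisfying $|\bar\partial\xi_i|\le C|\mathcal J|^{-2}$ on compact sets. The form $\psi_i=\bar\partial\xi_i|_{V_z}$ represents the Kodaira–Spencer class of $\partial/\partial z_i$.

Let $V'$ be the preimage of the $i$-th coordinate line through $z\in P^\circ$. Tensor the sequence
$$0\to\Omega^{p-1}_{V_z}\to\Omega^p_{V'}|_{V_z}\to\Omega^p_{V_z}\to0$$
with $K^{-1}$. Its connecting map is, up to sign, contraction with $\psi_i$. The connecting map of the corresponding untwisted sequence on $Z_z$ is $\theta_i$. The operation $\alpha\mapsto\tau\pi^*\alpha$ maps the first sequence to the second, so (2.1) commutes with the connecting maps. Therefore $u_I(z)$ has the Dolbeault representative
$$\pm\,\tau\,\pi^*(\psi^I\lrcorner\,1).$$

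Over a compact subset of $P\setminus D$ we have $|\tau|\le C\,\pi^*|\mathcal J|^{2n}$ by hypothesis. We also have $|\psi^I\lrcorner\,1|\le C|\mathcal J|^{-2|I|}$ with $|I|\le n$. Pullback does not increase pointwise norms, because $\omega_{\mathcal Z}\ge\pi^*\omega_{\mathcal V}$. So these representatives are uniformly bounded.

The fibres $Z_z$ have constant volume. The Hodge norm is the $L^2$ norm of the harmonic representative, which minimizes the $L^2$ norm in its Dolbeault class. This proves Step 2.

**Step 3: a plurisubharmonic function.** For $i\le a$ put $\Lambda_i=-\log|z_i|^2>1$ and $\kappa_i=|z_i|^{-2}\Lambda_i^{-2}$. For $i>a$ put $\kappa_i=1$. The function
$$\chi=-\sum_{i\le a}\log\Lambda_i+\sum_{i>a}|z_i|^2$$
is bounded above and has Levi form $|w|_\kappa^2=\sum\kappa_i|w_i|^2$. The Levi form of each $\log\kappa_i$ is at most $2|w|^2_\kappa$. On $P^\circ$ define
$$\phi_I=\log\|u_I\|^2-\sum_iI_i\log\kappa_i,\qquad\Phi=\max_{|I|\le n}\phi_I.$$

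Consider a point where $\Phi=\phi_I>-\infty$. Maximality gives $\|\theta_iu_I\|^2\le\kappa_i\|u_I\|^2$ there, for every $i$. By (H1) and Cauchy–Schwarz, at this point
$$\partial_w\bar\partial_w\phi_I\ge-(k+2n)|w|_\kappa^2.$$
Put $C_0=k+2n+1$. Then $\phi_I+C_0\chi$ is strictly plurisubharmonic near the point and touches $\Phi+C_0\chi$ from below. So the upper semicontinuous function $\Phi+C_0\chi$ satisfies the local sub-mean inequality on every complex line. Hence
$$\Psi=\Phi+C_0\chi+\sum_{i\le a}b_i\log|z_i|$$
is plurisubharmonic on $P^\circ$. By Step 2 it is locally bounded above along $\Sigma\setminus D$, so it extends plurisubharmonically to $P\setminus D$.

**Step 4: crossing $D$.** Let $Z\subset D$ be the union of $\operatorname{Sing}D$, $D\cap\Sigma$ and the exceptional set in the hypothesis. It has codimension at least two in $P$.

Near a point of $D\setminus Z$, (H2) gives $\|\theta_i\|^2\le C\kappa_i$. Hence $\Phi\le\log\nu+C'$ there, and the hypothesis shows that $\Psi$ is bounded above. Thus $\Psi$ extends plurisubharmonically to $P\setminus Z$.

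Plurisubharmonic functions extend across analytic sets of codimension at least two [GR]. So $\Psi$ is bounded above near $0$. Since $\phi_0\le\Phi$, we obtain
$$\nu\prod_{i\le a}|z_i|^{b_i}\le C\prod_{i\le a}\Lambda_i^{C_0}$$
on $P^\circ$ near $0$. By continuity of $\nu$, this holds at all nearby regular values of $g$ outside $D$. ∎

## 3. Auxiliary lemmas

**Lemma 3.1.** *On a polydisc with coordinates $y_0,\dots,y_n$, let $s=\prod y_i^{N_i}$ be a nonconstant monomial. Suppose that $a_i\ge cN_i$ for all $i$, and that $a_i>0$ when $N_i=0$. Then, as $s\to0$, the fibre integral of*
$$\prod|y_i|^{2a_i-2}\,|dy/ds|^2$$
*is $O(|s|^{2c-2}\,|\log|s||^n)$.*

*Proof.* Integrate out the variables with $N_i=0$. The remaining density is at most a constant times
$$|s|^{2c-2}\,\Big|\bigwedge d\log y_i\,\Big/\,d\log s\Big|^2.$$
In logarithmic coordinates, the integral of the second factor is a constant times the volume of a simplex. This simplex has dimension at most $n$ and size $O(|\log|s||)$. ∎

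The next lemma is an algebraic form of the iteration used for $L^{2/m}$ extension in [BP].

**Lemma 3.2.** *Let $S$ be a normal Cartier divisor in a normal Gorenstein germ $M$. Let $\Delta\geq0$ be $\mathbb Q$-Cartier with $S\not\subset\operatorname{Supp}\Delta$, and let $q\in(0,1]$ be rational. Suppose $h_0\in\mathcal O_S$ satisfies*
$$qv(h_0)+A_{S,\Delta|_S}(v)>0\quad\text{for all }v\text{ over }S.$$
*Given finitely many divisors $w\ne S$ over $M$, there is an extension $h\in\mathcal O_M$ of $h_0$ with $qw(h)+A_{M,S+\Delta}(w)>0$ for each of them.*

*Proof.* Assume $h_0\ne0$ and start with any extension $h$. Take a log resolution $\pi:Y\to M$ of $S+\Delta+\operatorname{div}h$ on which the given divisors appear. Write
$$K_Y+\tilde S+\Theta=\pi^*\big(K_M+S+\Delta+(1-q)\operatorname{div}h\big).$$
Relative Kawamata–Viehweg vanishing, in the analytic form of [Na], gives $R^1\pi_*\mathcal O_Y(-\lfloor\Theta\rfloor-\tilde S)=0$. Thus
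$$\pi_*\mathcal O_Y(-\lfloor\Theta\rfloor)\to\pi_*\mathcal O_{\tilde S}(-\lfloor\Theta|_{\tilde S}\rfloor)$$
is surjective.

By adjunction, a prime divisor $v$ on $\tilde S$ has coefficient
$$1-A_{S,\Delta|_S}(v)+(1-q)v(h_0)<1+v(h_0)$$
in $\Theta|_{\tilde S}$. So $h_0$ lies in the target. Let $h'$ be a preimage. It is holomorphic, since the negative part of $\Theta$ is exceptional.

Put $e_w(h)=qw(h)+A_{M,S+\Delta}(w)$. The inequality $w(h')>\operatorname{coeff}_w\Theta-1$ reads
$$w(h')>w(h)-e_w(h),\qquad\text{and so}\qquad e_w(h')>(1-q)e_w(h).$$
If $e_w(h)>0$, then $e_w(h')>0$. Otherwise $w(h')\ge w(h)+1$. After finitely many repetitions, every $e_w$ is positive. ∎

**Corollary 3.3.** *For an isolated singularity $X=\{f=0\}$ and $m\ge2$,*
$$\mathfrak a_m(\mathbb C^{n+1},X)\,\mathcal O_X=\mathfrak a_m(X),\qquad\lambda_m(X)=\ell_{m,1}(f)-\ell_{m,1-1/m}(f).$$

*Proof.* The inclusion $\subset$ follows from adjunction on a log resolution. If $X$ is lc, both ideals are trivial by inversion of adjunction [Ka].

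Otherwise every $h_0\in\mathfrak a_m(X)$ vanishes at $0$. It therefore satisfies the hypothesis of Lemma 3.2 for $X\subset\mathbb C^{n+1}$, $\Delta=0$ and $q=1/m+\epsilon$. Apply the lemma to the exceptional divisors $w$ of a fixed log resolution. For small $\epsilon$, integrality turns its conclusion into $w(h)+mA_{\mathbb C^{n+1},X}(w)\ge0$. This proves the first equality.

The second follows from the first, because $\mathfrak a_m(\mathbb C^{n+1},X):f=\mathfrak a_m(\mathbb C^{n+1},(1-\tfrac1m)X)$. ∎

## 4. The polar multiplicity bounds the defect

Let $F$ be as in Theorem B. Put $R=\mathbb C\{x,t\}$ and $J=(\partial F/\partial x_0,\dots,\partial F/\partial x_n)$. For an ideal $\mathcal I$, write $\mathcal I|_t$ for its image in the structure sheaf of the fibre over $t$.

Choose a representative $B\times T$ on which $V(J)$ is finite over $T$ and meets $t=0$ only at the origin. Put $T^*=T\setminus\{0\}$.

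### The polar multiplicity

The partial derivatives and $t$ form a regular sequence in $R$. Hence $\operatorname{gr}_J(R)=(R/J)[y_0,\dots,y_n]$, and $R/J$ is free of rank $\mu(f_0)$ over $\mathbb C\{t\}$. Saturate with respect to $F$:
$$Q_j=J^j:F^\infty,\qquad G=\operatorname{gr}_J(R)/(0:F^\infty)=(R/Q_1)[y_0,\dots,y_n].$$
After cutting with $t$, we obtain a standard graded algebra $G/tG$ over an Artinian ring. Its polar multiplicity $m^0_n(G/tG)$ is its ordinary multiplicity [CR, Proposition 2.10(i)], namely $\dim R/(Q_1+(t))$.

**Lemma 4.1.** *We have $m_n^0(G/tG)=\rho$, and $R/Q_j$ is free over $\mathbb C\{t\}$ of rank $\binom{j+n}{n+1}\rho$.*

*Proof.* The module $R/J^j$ is filtered by $\binom{j+n}{n+1}$ copies of $R/J$. So its associated primes are the minimal primes of $J$, none of which contains $t$. Saturation keeps exactly the components not contained in $\{F=0\}$. Thus $R/Q_j$ is free.

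By additivity of length at these components, its rank is $\binom{j+n}{n+1}$ times that of $R/Q_1$. The latter rank is the sum of the Milnor numbers of the critical points of $f_t$ off $X_t$, which is $\rho$. ∎

### The flat limit

Take a log resolution $\Pi:Y\to B\times T$ of $\mathcal X$ that is an isomorphism outside $\operatorname{Sing}\mathcal X$. Let $v_i$ be the exceptional divisors that dominate $T$. Put $N_i=v_i(F)$ and $A_i=A_{B\times T}(v_i)$.

Along a branch of $V(J,F)$ we have $0=dF=(\partial F/\partial t)\,dt$. So $V(J,F)=\operatorname{Sing}\mathcal X$ over $T^*$. By generic smoothness, we may shrink $T$ so that $Y$ and all strata of the total transform of $\mathcal X$ are smooth over $T^*$. For $t\ne0$, the fibre $Y_t$ is then a log resolution of $X_t$ with the same numbers $(N_i,A_i)$.

Define the coherent ideal
$$\mathcal A_{m,c}=\{h:\ v_i(h)+m(A_i-cN_i)\ge0\ \text{ for all }i\}.$$
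The quotient $\mathcal O/\mathcal A_{m,c}$ is finite and torsion-free over $\mathcal O_T$, hence locally free.

The ideal $\mathcal A_{m,c}$ is the direct image of a line bundle on $Y$. The first higher direct image of this line bundle is finite over $T$, so its $\mathcal O_T$-torsion has discrete support. Base change therefore gives
$$\mathcal A_{m,c}|_t=\mathfrak a_m(B,cX_t)\quad\text{for }t\text{ outside a closed discrete subset of }T.\tag{4.1}$$

**Theorem 4.2.** *At the origin,*
$$(\mathcal A_{m,c}\cap Q_{2nm})|_0\ \subset\ \mathfrak a_m(\mathbb C^{n+1},cX_0)\ \subset\ \mathcal A_{m,c}|_0.$$

*Proof.* The case $c=0$ is trivial, so assume $c>0$.

**The second inclusion.** Let $h_0\in\mathfrak a_m(\mathbb C^{n+1},cX_0)$, and let $c'\in(0,c)$ be rational. Lemma 3.2 applies with $M=\mathbb C^{n+2}$, $S=\{t=0\}$, $\Delta=c'\mathcal X$ and $q=1/m$. It gives an extension $h$ with $v_i(h)+m(A_i-c'N_i)>0$ for all $i$. The $v_i(h)$ are integers, so $h\in\mathcal A_{m,c}$ if $c'$ is close enough to $c$.

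**The first inclusion.** Put $\mathcal C=\mathcal A_{m,c}\cap Q_{2nm}$. The module $R/\mathcal C$ embeds in $R/\mathcal A_{m,c}\oplus R/Q_{2nm}$. It is therefore free over $\mathbb C\{t\}$, say of rank $L$. The ideal $\mathcal C$ and the number $L$ are compatible with coordinate changes that preserve $t$. Put $\mu=\mu(f_0)$ and fix
$$d\ge\max(L+n+2,\ \mu+2).$$

*Step 1: polynomial form.* The germ $f_0$ is $(\mu+1)$-determined [AGV]. We may therefore replace it by its $(\mu+1)$-jet plus a general polynomial with terms of degrees $\mu+2,\dots,d$. By Bertini's theorem, the closure of $X_0$ in $\mathbb P^{n+1}$ is then smooth away from the origin.

By the versality theorem for functions [AGV], a further coordinate change preserving $t$ gives
$$F=f_0+\sum_j a_j(t)e_j(x),\qquad a_j(0)=0.$$
Here the $e_j$ form a monomial basis of the Milnor algebra, so they have degree less than $\mu$.

Since $(x)^L\subset\mathcal C|_0$, the ideal $\mathcal C|_0$ is generated by polynomials of degree at most $L$. By Nakayama's lemma, the map $\mathbb C\{t\}[x]_{\le L}\to R/\mathcal C$ is surjective. It splits because the target is free. Hence each such generator $h_0$ lifts to some $h\in\mathcal C$ that is polynomial in $x$ of degree at most $L$. It suffices to show that $h_0\in\mathfrak a_m(\mathbb C^{n+1},cX_0)$.

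*Step 2: a projective family.* Let $P$ be a small bidisc with coordinates $(s,t)$, and let $D=\{s=0\}$. Let $\mathcal V\subset\mathbb P^{n+1}\times P$ be the closure of $\{F(x,t)=s\}$.

By properness, all critical points of $g:\mathcal V\to P$ lie in a small neighbourhood of the origin. There $\mathcal V$ is the graph of $F$ and $g=(F,t)$. Thus $\mathcal V$ is smooth, and $\mathcal J=J$ near the critical locus.

By adjunction $K_{\mathcal V/P}=\mathcal O(d-n-2)$. Since $\deg_xh\le m(d-n-2)$, the form
$$\sigma=h\cdot\big(dx_0\wedge\dots\wedge dx_n\,/\,d_xF\big)^{\otimes m}$$
is a holomorphic section of $K_{\mathcal V/P}^{\otimes m}$. Because $h\in J^{2nm}:F^\infty$, it lies in $\mathcal J^{2nm}K_{\mathcal V/P}^{\otimes m}$ over $s\neq0$.

*Step 3: the estimate for $t\ne0$.* Fix a small $t_0\ne0$ and consider $\nu$ near $(0,t_0)$. Neighbourhoods of smooth points of the fibre make bounded contributions.

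Cover the preimage in $Y$ of the singular points by finitely many charts. We can choose coordinates $(y,t)$ in which $F$ is a monomial in $y$. Lemma 3.1 applies, uniformly in $t$, with these exponents:

- for an exceptional divisor, $a_i=A_i+v_i(h)/m\ge cN_i$;
- for the strict transform of $\mathcal X$, $a=N=1$;
- for the remaining coordinates, $a=1$ and $N=0$.

Hence $|s|^{2-2c+\epsilon}\nu$ is bounded near every point of $D\setminus\{0\}$, for every $\epsilon>0$.

*Step 4: the special fibre.* The points $(s,0)$ with $s\ne0$ are regular values of $g$. Proposition 2.1 now gives
$$\nu(s,0)=O(|s|^{2c-2-\epsilon})\quad\text{for every }\epsilon>0.$$
For $c'<c$ and a small ball $B'$, Fubini's theorem yields
$$\int_{B'}|h_0|^{2/m}|f_0|^{-2c'}\,|dx|^2\le C\int\nu(s,0)\,|s|^{-2c'}\,|ds|^2<\infty .$$
Pulling back to a modification shows that $v(h_0)/m+A_{\mathbb C^{n+1}}(v)-c'v(f_0)>0$ for every divisor $v$. Letting $c'\to c$ proves the first inclusion. ∎

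Take colengths in Theorem 4.2. By Lemma 4.1 and the embedding $R/\mathcal C\subset R/\mathcal A_{m,c}\oplus R/Q_{2nm}$,
$$0\le\ell_{m,c}(f_0)-\operatorname{rank}_{\mathbb C\{t\}}(R/\mathcal A_{m,c})\le\binom{2nm+n}{n+1}\,m_n^0(G/tG).\tag{4.2}$$

## 5. Proofs of Theorems A and B

Assume that the family is μ-constant. The assertions are local on $T$, so we use the representative of §4. Now $\rho=0$, so $Q_j=R$ for every $j$ by Lemma 4.1. Applying Theorem 4.2 at each point of $\{0\}\times T$ gives
$$\mathcal A_{m,c}|_t=\mathfrak a_m(B,cX_t)\quad\text{for all }t,\ m,\ c.\tag{5.1}$$

### Constancy of $\ell_{m,c}$, $\lambda_m$ and the volume

Since $\mathcal O/\mathcal A_{m,c}$ is locally free over $T$, (5.1) shows that $\ell_{m,c}(f_t)$ is constant. By Corollary 3.3, $\lambda_m(X_t)$ is constant for $m\ge2$, and hence so is the volume.

For $m\geq2$ put $\mathcal L_m=\mathcal A_{m,1}\mathcal O_{\mathcal X}$. By Corollary 3.3, $\mathcal L_m|_t=\mathfrak a_m(X_t)$. These ideals have constant colength, so $\mathcal O_{\mathcal X}/\mathcal L_m$ is also locally free over $T$.

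### Constancy of $\delta_m$

The strict transform of $\mathcal X$ in $Y$ is a resolution of $\mathcal X$. Let $w$ run over its exceptional divisors that dominate $T$, and put
$$\mathcal D_m=\{h\in\mathcal O_{\mathcal X}:\ w(h)+mA_{\mathcal X}(w)>0\ \text{ for all such }w\}.$$
As in (4.1), $\mathcal O_{\mathcal X}/\mathcal D_m$ is locally free over $T$, and its rank is $\delta_m(X_t)$ for small $t\ne0$. It suffices to prove $\mathcal D_m|_0=\mathfrak d_m(X_0)$, since the same argument applies at every point of $T$.

The inclusion $\supset$ is Lemma 3.2 for $X_0\subset\mathcal X$ with $q=1/m$. This recovers Ishii's semicontinuity [I1].

Conversely, let $h\in\mathcal D_m$ and put $h_0=h|_{X_0}$. For large $j$,
$$w(h^j)+(jm+1)A_{\mathcal X}(w)\ge0$$
for each $w$. So $h^j|_{X_t}\in\mathfrak a_{jm+1}(X_t)$ for small $t\ne0$. Local freeness of $\mathcal O_{\mathcal X}/\mathcal L_{jm+1}$ then gives $h^j\in\mathcal L_{jm+1}$. Restricting to $t=0$, we find
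$$j\big(v(h_0)+mA_{X_0}(v)\big)+A_{X_0}(v)\ge0\quad\text{for all }v\text{ over }X_0.$$

We need $v(h_0)+mA_{X_0}(v)>0$. If $A_{X_0}(v)<0$, this follows from the last inequality. If $A_{X_0}(v)>0$, it is automatic.

If $A_{X_0}(v)=0$, then $v$ is centred at the origin, and we only need $h(0)=0$. If $h$ were a unit, all $A_{\mathcal X}(w)$ would be positive, so $\delta_1(X_t)=0$ for $t\neq0$. Constancy of the geometric genus [Va, Sa] would give $\delta_1(X_0)=0$. This contradicts $A_{X_0}(v)=0$. Theorem A(1) is proved.

### The simultaneous modification

For $m\ge2$, let $\mathcal I_m$ be $\mathcal L_m$ or $\mathcal A_{m,1}$, according to the choice of $(M,\Delta)$. Then $\mathcal I_m\mathcal I_{m'}\subset\mathcal I_{m+m'}$. Flatness of $\mathcal O_M/\mathcal I_m$ gives
$$\mathcal I_m/(t-t_0)\mathcal I_m=\mathfrak a_m(M_{t_0},\Delta_{t_0})\quad\text{for every }t_0.\tag{5.2}$$
By [OX], there is $k\ge2$ with $\mathfrak a_{jk}(M_0,\Delta_0)=\mathfrak a_k(M_0,\Delta_0)^j$ for all $j$. Nakayama's lemma gives $\mathcal I_{jk}=\mathcal I_k^j$ at the origin.

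We check that these equalities hold on one neighbourhood for all $j$. Over a small closed disc, $\operatorname{gr}_{\mathcal I_k}\mathcal O_M$ is a finitely generated algebra over the ring of holomorphic functions near that disc. This ring is a principal ideal domain. By generic freeness, after shrinking $T$, all $\mathcal O_M/\mathcal I_k^j$ are locally free over $T^*$. Their subsheaves $\mathcal I_{jk}/\mathcal I_k^j$ are then locally free on the connected set $T^*$. They vanish near $0$, so they vanish everywhere.

Let $\pi:W\to M$ be the blow-up of $\mathcal I_k$. It is flat over $T$, and by (5.2)
$$W_t=\operatorname{Proj}\bigoplus_j\mathfrak a_{jk}(M_t,\Delta_t)$$
is the lc modification of $(M_t,\Delta_t)$. The fibres are normal, so $W$ is normal.

Write $\mathcal I_k\mathcal O_W=\mathcal O_W(-H)$, and define $\Delta_W$ by
$$K_W+\Delta_W=\pi^*(K_M+\Delta)-\tfrac1kH .$$
The right side is $\mathbb Q$-Cartier. By the definition of $\mathfrak a_{jk}$, it restricts on $W_t$ to the log canonical divisor of the lc modification. The map $W\to T$ is smooth at the codimension-one points of every fibre, so adjunction shows that $\Delta_W|_{W_t}$ is the boundary of that modification. This proves Theorem A(2). ∎

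### Proof of Theorem B

For fixed $m$ and $c$, (4.1), (4.2) and Lemma 4.1 give the inequality for $t$ outside a discrete set.

Shrink $T$, independently of $m$ and $c$, so that $\operatorname{Sing}\mathcal X$ is an unramified cover of $T^*$ with constant Milnor number along each branch. By Theorem A(1), the sum $\sum_x\ell_{m,c}(f_t,x)$ is constant on $T^*$. So the inequality holds on all of $T^*$. ∎

## 6. Proof of Theorem C

Let $n$ be the fibre dimension. We use the following standard facts.

- The canonical models of the fibres of $V\to U$ form a stable family [Si, BCHM].
- Stable varieties of fixed dimension and volume form a proper Deligne–Mumford stack with projective coarse space $\overline M$. For sufficiently divisible $m$, the direct image of $\omega^{[m]}$ in a stable family is locally free and commutes with base change. Its determinant descends to an ample $\mathbb Q$-line bundle $\lambda$ on $\overline M$ [K1, Fj, K2].
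- Fibre products of stable families are stable [BHPS]. Over a smooth base, a stable family with normal general fibre forms an lc pair with the preimage of any smooth divisor [K2, Chapter 4].

Fix such an $m$. By properness of the stack, there is a projective, generically finite surjection $p:S'\to S$, with $S'$ smooth, such that the pulled-back canonical models extend to a stable family $V'\to S'$. Let $\lambda'$ be the determinant of its $m$-canonical direct image. It is the pullback of $\lambda$, so it is nef.

**Step 1: a determinant form.** The extension problem is local on $S$. Let $\mathcal E$ be the direct image of $\omega_{V/U}^{m}$, and let $r$ be its rank. The line bundle $\det\mathcal E$ extends to $S$, so after shrinking $S$ it has a generator $e$.

We use Viehweg's fibre product trick. Through $\det\mathcal E\subset\mathcal E^{\otimes r}$, the section $e$ is a relative $m$-canonical form $\sigma$ on the $r$-fold fibre product $V^r\to U$. Extend $V^r$ to a smooth variety $\mathcal V$ projective over $S$. Let $\nu$ be the fibre integral of $|\sigma|^{2/m}$. Since $\mathcal J$ is trivial over $U$, the vanishing condition in Proposition 2.1 holds.

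Let $\Gamma$ be the divisor of $p^*e$ as a rational section of $\lambda'$. Since $\overline M$ is projective, the moduli map extends outside a subset of codimension two in $S$. There $e$ is a rational section of the pullback of $\lambda$, with divisor $\sum\alpha_iD_i$ for some $\alpha_i\in\mathbb Q$. Therefore
$$\Gamma_0=\Gamma-p^*\sum\alpha_iD_i$$
is supported over a subset of codimension at least two.

**Step 2: two estimates on $S'$.** Locally on $S'$, write $p^*e=\gamma e'$, where $e'$ generates $\lambda'$. The fibre integral is a birational invariant. Hence over $p^{-1}(U)$,
$$\nu\circ p=|\gamma|^{2/m}\nu',$$
where $\nu'$ is the fibre integral of $|e'|^{2/m}$ on $(V')^r$. We claim:

(a) $\nu'$ is bounded below by a positive constant near every point of $S'$.

(b) Near a general point of a component $\{s=0\}$ of $p^{-1}(D)$, we have $\nu'=O(|\log|s||^{nr})$.

For (a), base change shows that $e'$ is nonzero on every fibre of $(V')^r$. The fibres are reduced, so on each fibre $e'$ is nonzero at some point where the family is smooth. Integrating near that point gives the bound.

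For (b), take a log resolution of $((V')^r,\{s=0\})$. By generic smoothness, over a general point of $\{s=0\}$ it has charts in which $s=\prod y_i^{N_i}$ and the other coordinates of $S'$ are parameters. Let $a_i$ be the log discrepancy of $\{y_i=0\}$ with respect to $(V')^r$. Log canonicity of the pair gives $a_i\ge N_i$. If $N_i=0$, then $a_i>0$, because the fibres over $p^{-1}(U)$ have canonical singularities. Lemma 3.1 with $c=1$ gives (b).

**Step 3: the divisor $\Gamma_0$ vanishes.** Let $z_i$ be local equations of the $D_i$. By (b) and properness of $p$, for every $\epsilon>0$ the function
$$\nu\prod|z_i|^{-2\alpha_i/m+\epsilon}$$
is locally bounded along $D$ outside a subset of codimension two in $S$. By Proposition 2.1, it is locally bounded everywhere, again for every $\epsilon>0$. Combining this with (a) gives
$$|\gamma|^{2/m}\le C_\epsilon\prod|p^*z_i|^{2\alpha_i/m-\epsilon}.$$
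Compare orders of vanishing and let $\epsilon\to0$. We obtain $\Gamma_0\ge0$.

On the other hand, $\Gamma_0$ is $p$-nef, and it is exceptional for the birational part of the Stein factorization of $p$. The negativity lemma [KM, Lemma 3.39] gives $\Gamma_0\le0$. Hence $\Gamma_0=0$.

**Step 4: conclusion.** It follows that $\lambda'$ has degree zero on every curve contracted by $p$. Since $\lambda$ is ample, $S'\to\overline M$ maps each fibre of $p$ to a finite set. The closure of the graph of $U\to\overline M$ is therefore finite and birational over the normal variety $S$. It is thus isomorphic to $S$, which proves the first assertion.

For the second assertion we use the purity argument of Abramovich–Vistoli [AV]. By hypothesis, $S\to\overline M$ lifts to the moduli stack outside a subset of codimension two. Étale locally on $\overline M$, the stack is a quotient $[Z/H]$, with $H$ a finite group and $Z$ finite over the coarse space.

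The lift is an $H$-torsor with an equivariant map to $Z$. The torsor extends by purity of the branch locus. The map extends because its source is normal and $Z$ is finite over the coarse space. These local extensions glue because the stack is separated. ∎

## References

- [AV] D. Abramovich, A. Vistoli, *Compactifying the space of stable maps*, J. Amer. Math. Soc. 15 (2002).
- [AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of Differentiable Maps I*, Birkhäuser, 1985.
- [BP] B. Berndtsson, M. Păun, *Bergman kernels and subadjunction*, arXiv:1002.4145.
- [BHPS] B. Bhatt, W. Ho, Zs. Patakfalvi, C. Schnell, *Moduli of products of stable varieties*, Compos. Math. 149 (2013).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [BdFF] S. Boucksom, T. de Fernex, C. Favre, *The volume of an isolated singularity*, Duke Math. J. 161 (2012).
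- [CR] Y. Cid-Ruiz, *Polar multiplicities and integral dependence*, arXiv preprint, January 2024.
- [dJO] A. J. de Jong, F. Oort, *On extending families of curves*, J. Algebraic Geom. 6 (1997).
- [FP] J. Fernández de Bobadilla, T. Pełka, *Symplectic monodromy at radius zero and equimultiplicity of μ-constant families*, Ann. of Math. 200 (2024).
- [Fj] O. Fujino, *Semipositivity theorems for moduli problems*, Ann. of Math. 187 (2018).
- [Fu] M. Fulger, *Local volumes on normal algebraic varieties*, arXiv:1105.2981.
- [GR] H. Grauert, R. Remmert, *Plurisubharmonische Funktionen in komplexen Räumen*, Math. Z. 65 (1956).
- [Gr] P. Griffiths, *Periods of integrals on algebraic manifolds III*, Publ. Math. IHÉS 38 (1970).
- [He] A. Hennings, *A remark on extension of log-pluricanonical forms for nondegenerate hypersurfaces*, arXiv:1906.08321.
- [I1] S. Ishii, *Small deformations of normal singularities*, Math. Ann. 275 (1986).
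- [I2] S. Ishii, *The canonical modifications by weighted blow-ups*, arXiv:alg-geom/9601017.
- [Ka] M. Kawakita, *Inversion of adjunction on log canonicity*, Invent. Math. 167 (2007).
- [K1] J. Kollár, *Projectivity of complete moduli*, J. Differential Geom. 32 (1990).
- [K2] J. Kollár, *Families of Varieties of General Type*, Cambridge Univ. Press, 2023.
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.
- [LR] Lê D. T., C. P. Ramanujam, *The invariance of Milnor's number implies the invariance of the topological type*, Amer. J. Math. 98 (1976).
- [LMS] M. Leyton-Álvarez, H. Mourtada, M. Spivakovsky, *Newton non-degenerate μ-constant deformations admit simultaneous embedded resolutions*, arXiv:2001.10316.
- [Na] N. Nakayama, *The lower semi-continuity of the plurigenera of complex varieties*, Adv. Stud. Pure Math. 10 (1987).
- [OX] Y. Odaka, C. Xu, *Log-canonical models of singular pairs and its applications*, Math. Res. Lett. 19 (2012).
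- [Ok] T. Okuma, *On (−P·P)-constant deformations of Gorenstein surface singularities*, Comment. Math. Helv. 79 (2004).
- [OA] OpenAI, *Topological triviality of μ-constant families of surface singularities*, preprint, September 2026, github.com/openai/math.
- [PS] M. Popa, C. Schnell, *Viehweg's hyperbolicity conjecture for families with maximal variation*, Invent. Math. 208 (2017).
- [Sa] M. Saito, *On the exponents and the geometric genus of an isolated hypersurface singularity*, Proc. Sympos. Pure Math. 40 (1983).
- [Sc] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).
- [Si] Y.-T. Siu, *Invariance of plurigenera*, Invent. Math. 134 (1998).
- [Te] B. Teissier, *Résolution simultanée I, II*, Lecture Notes in Math. 777, Springer, 1980.
- [TY] W.-K. To, S.-K. Yeung, *Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds*, Ann. of Math. 181 (2015).
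- [Va] A. Varchenko, *The complex exponent of a singularity does not change along strata μ = const*, Funct. Anal. Appl. 16 (1982).
- [VZ] E. Viehweg, K. Zuo, *On the Brody hyperbolicity of moduli spaces for canonically polarized manifolds*, Duke Math. J. 118 (2003).
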